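\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}\newcommand{\C}{\mathbb C}\newcommand{\DD}{\mathbb D}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\HS}{\mathrm{HS}}\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}\newcommand{\cc}{\mathfrak c}
\newcommand{\bK}{\mathbf K}\newcommand{\bU}{\mathbf U}\newcommand{\bP}{\mathbf P}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[Th]{Remark}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}

\title[Fluctuations in the deformed Single Ring Theorem]{Fluctuations for non-analytic test functions\\ in the deformed Single Ring Theorem}
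\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=A+TU$, where $U$ is a Haar unitary matrix and $A$, $T$ and $T^{-1}AT$ are bounded deterministic matrices. The matrix $A$ need not be normal. For every $C^2$ function $f$, we show that the sum of $f$ over the eigenvalues of $X$ is within $O(1)$ of its free probability prediction, in $L^2$. When $(A,T)$ has a limit and a no-outlier condition holds, the fluctuations are Gaussian, with an explicit covariance. No regularity of the Brown measure is required, and $f$ may cross the edge of the spectrum. As corollaries, we get central limit theorems for $A+U\Sigma V^*$ and for sums of independent Haar unitary matrices.
\end{abstract}
\maketitle

\section{Introduction}

The Single Ring Theorem of Guionnet, Krishnapur and Zeitouni \cite{GKZ} says that the eigenvalues of $U\Sigma V^*$, for $U,V$ independent Haar unitary matrices and $\Sigma$ deterministic, asymptotically fill an annulus. Adding a deterministic matrix $A$ destroys the rotational symmetry. Ho and Zhong \cite{HZ} proved, under some hypotheses, that the limit is then the Brown measure computed in \cite{BZ}. Its support need not be an annulus.

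This paper is about the next order. We consider
\[
X=A+TU,\qquad \Tr f(X):=\sum_{i=1}^Nf(\lambda_i),
\]
where $\lambda_1,\dots,\lambda_N$ are the eigenvalues of $X$ and $f$ is any $C^2$ function. Conditioning reduces $A+U\Sigma V^*$ to this form. We prove that:
\begin{itemize}
\item[--] the bias and the variance of $\Tr f(X)$ are bounded independently of $N$ (Theorem \ref{th:var});
\item[--] in the absence of outliers, $\Tr f(X)-\E\Tr f(X)$ has a Gaussian limit (Theorem \ref{th:clt}).
\end{itemize}

\subsection{Linear spectral statistics}
For matrices with i.i.d.\ entries, Rider and Silverstein \cite{RS} treated analytic test functions. Rider and Vir\'ag \cite{RV} treated non-analytic ones for the Ginibre ensemble and found the Gaussian Free Field. Cipolloni, Erd\H os and Schr\"oder \cite{CES} extended this to general entries, using local laws for products of resolvents and Dyson Brownian motion.

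For the single ring, Benaych-Georges and Rochet \cite{BGR} proved a central limit theorem for functions analytic near the annulus. Such functions only see the logarithmic potential outside the spectrum. They left open the case of $C^2$ functions, and asked whether a Gaussian Free Field appears inside the ring and how it depends on the singular values. The case $A=0$ of Theorem \ref{th:clt} answers these questions (Remark \ref{rk:ring}). Our subject is the deformed model, where there is no symmetry in the plane and no known formula for the joint law of the eigenvalues.

\subsection{Rate of convergence}
The local laws of \cite{BES} (for $A=0$) and \cite{HZ} control $\Tr f(X)$ up to an unbounded error, for $f$ supported in the bulk. For sums of Haar unitary matrices, the first order limit is due to Basak and Dembo \cite{BD}. Convergence to the Brown measure has recently been proved for polynomials in Gaussian matrices \cite{Han,CKMYZ}. Theorem \ref{th:var} gives the optimal rate $1/N$ in our setting, in the whole plane.

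\subsection{Organisation of the paper and proofs}
The results are stated in Section \ref{s:main} and proved in Sections \ref{s:var}--\ref{s:cor}. Standard tools are collected in the appendix.

We use no local law and no least singular value estimate. Instead we expand $\log|\det(X-z)|$ along the irreducible representations of the unitary group, and proceed in three steps.

First, we give a positive integral formula for expected log-determinants (Proposition \ref{p:exact}). It rests on identities of Dedieu and Shub \cite{DS} and of Fyodorov and Khoruzhenko \cite{FK}, and it can be viewed as an integrated form of the mean eigenvalue density found by Wei and Fyodorov \cite{WF}. It makes the smoothing of the log-determinant by Hua's Poisson kernel explicit.

Second, we show that high frequencies cancel after integration in $z$. The smoothed gradient at $w$ is an average over approximate eigenvectors. We freeze one of them, as in partial Schur decomposition arguments for eigenvector overlaps \cite{Fy}, and show that it is almost orthogonal to the approximate eigenvectors at $z$.

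Third, we identify each low frequency component with a trace of non-backtracking words, by an identity of Ihara--Bass type. Second order freeness \cite{MSS} then gives the Gaussian limit.

\section{Main results}\label{s:main}

Let $N\ge3$, let $U$ be Haar distributed on $\mathrm U(N)$, and let $A,T$ be deterministic $N\times N$ matrices with $T$ invertible. We write $\|\cdot\|$ for the operator norm and $\tr=N^{-1}\Tr$. For $z\in\C$ and $s\in[0,1]$, set
\[
Y_z=A-z,\qquad H_z(s)=sY_zY_z^*+(1-s)TT^*,\qquad
\mu_N=\frac1{4\pi N}\,\Delta_z\max_{0\le s\le1}\log\det H_z(s).
\]
The maximum is subharmonic and grows like $2N\log|z|$, so $\mu_N$ is a probability measure. By the determinant formula of \cite{HS}, it is the Brown measure of $A+Tu$ for a free Haar unitary $u$. The proofs do not use this fact.

\begin{assum}\label{a1}
There is $R\ge1$, independent of $N$, such that $\|A\|,\|T\|,\|T^{-1}AT\|\le R$.
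\end{assum}

For bounded $A$ and $T$, this holds if $T^{-1}$ is bounded, whatever $A$ is. It also holds if $A$ commutes with $T$, however small the singular values of $T$ are.

Let $\DD=\{|z|<3R\}$. The eigenvalues lie in $\{|z|\le2R\}$, so we lose nothing by taking real test functions in $C^2_c(\DD)$.

\begin{Th}\label{th:var}
\textup{(i)} There is an absolute constant $C$ such that, for all $A,T$ and all $f\in C_c^2(\C)$,
\[
\Big|\E\Tr f(X)-N\int f\,d\mu_N\Big|\le C\|\Delta f\|_{L^1}.
\]
\textup{(ii)} Under Assumption \ref{a1}, $\Var\Tr f(X)\le C_R\|\Delta f\|_\infty^2$ for all $f\in C^2_c(\DD)$.
\end{Th}

\begin{assum}\label{a2}
As $N\to\infty$, the pair $(A,T)$ converges in $*$-distribution.
\end{assum}

We write $\tau=\lim_N\tr$ whenever the limit exists. By Lemma \ref{l:reg}, for almost every $z$ the function
\[
m_z(s)=\tau\big((Y_zY_z^*-TT^*)H_z(s)^{-1}\big)
\]
is well defined, continuous and strictly decreasing on $(0,1)$. Let $p(z)$ be its zero if it has one. Otherwise put $p(z)=0$ if $m_z<0$ and $p(z)=1$ if $m_z>0$. The \emph{bulk} is $\Omega=\{0<p<1\}$.

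\begin{assum}[no outliers]\label{a3}
For almost every $z$ with $p(z)=0$, $\limsup_N\|T^{-1}Y_z\|<\infty$. For almost every $z$ with $p(z)=1$, $\limsup_N\|Y_z^{-1}T\|<\infty$.
\end{assum}

Nothing is required on $\Omega$. The assumption holds for instance if $T^{-1}$ is bounded and $A$ is Hermitian or unitary. For $A=0$, it holds if $T^{-1}$ is bounded whenever the ring has a hole, as is assumed in \cite{BGR}.

With $H_z=H_z(p(z))$, define
\[
\Lambda_z=T^*H_z^{-1}Y_z,\qquad M_z=Y_z^*H_z^{-1}Y_z-1,\qquad M'_z=T^*H_z^{-1}T-1,
\]
\begin{equation}\label{e:C}
\mathcal C(z,w)=-\log\Big(\big|1-\tau(\Lambda_z\Lambda_w^*)\big|^2-\tau(M_zM_w)\,\tau(M'_zM'_w)\Big).
\end{equation}

\begin{Th}\label{th:clt}
Under Assumptions \ref{a1}--\ref{a3}, $\mathcal C$ is integrable on $\DD^2$. For $f_1,\dots,f_k\in C_c^2(\DD)$, the vector $(\Tr f_j(X)-\E\Tr f_j(X))_{j\le k}$ converges in distribution to a centered Gaussian vector $(\mathcal G(f_j))_{j\le k}$ with
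\[
\E\,\mathcal G(f)\mathcal G(g)=\frac1{16\pi^2}\iint\Delta f(z)\,\Delta g(w)\,\mathcal C(z,w)\,d^2z\,d^2w .
\]
\end{Th}

\begin{rmk}[Single ring and Gaussian Free Field]\label{rk:ring}
Let $A=0$, $z,w\in\Omega$, $p=p(z)$ and $m=\tau(TT^*H_z^{-1}H_w^{-1})$. The equation for $p(w)$ gives $\tau(|w|^2H_w^{-1})=\tau(TT^*H_w^{-1})=1$. Inserting $H_zH_z^{-1}$ in these two traces, we find
\[
\tau(M_zM_w)=\tfrac{1-p}p(1-|w|^2m),\qquad \tau(M'_zM'_w)=\tfrac p{1-p}(1-|z|^2m).
\]
Since $\tau(\Lambda_z\Lambda_w^*)=z\bar wm$, it follows that
\[
\mathcal C(z,w)=-\log|z-w|^2-\log\tau(TT^*H_z^{-1}H_w^{-1}).
\]
The first term is the covariance of the Gaussian Free Field. The second one carries the dependence on the singular values, and it depends only on $|z|$ and $|w|$. Outside the ring, \eqref{e:C} agrees with the covariance of the characteristic polynomial in \cite{BGR}.
\end{rmk}

\begin{rmk}[On the hypotheses]
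Assumption \ref{a3} cannot be dropped. Take $A=0$ and $T=\operatorname{diag}(\eps_N,1,\dots,1)$, with $\eps_N\to0$ fast enough. Away from $0$, the eigenvalues in the open unit disc converge to the zeros of the hyperbolic Gaussian analytic function \cite{Kr}. So $\Tr f(X)$ can have a nondegenerate nonnegative limit, which is not Gaussian. The bound on $T^{-1}AT$ is used only in Lemma \ref{l:left}, and we do not know whether it is needed. Haar orthogonal matrices are not covered.
\end{rmk}

\begin{cor}[Universal bias]\label{c:mean}
Under Assumptions \ref{a1}--\ref{a3}, suppose that for almost every $z\notin\Omega$ the function $m_z$ does not tend to $0$ at $p(z)$. Then
\[
\E\Tr f(X)-N\int f\,d\mu_N\longrightarrow\frac1{8\pi}\int_\Omega\Delta f\,d^2z .
\]
\end{cor}

The matrices $A$ and $T$ may also be random.

\begin{cor}[Polynomial deformations]\label{c:poly}
Let $A,T$ be fixed $*$-polynomials in bounded deterministic matrices and in independent Haar unitary matrices $V_1,\dots,V_l$, independent of $U$. Suppose that $T^{-1}$ is uniformly bounded. Then $\Var\Tr f(A+TU)\le C\|\Delta f\|_\infty^2$.

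Suppose moreover that the deterministic matrices converge in $*$-distribution. Suppose also that, for almost every $z$ with $p(z)=1$, there is $C_z$ such that almost surely $\|Y_z^{-1}\|\le C_z$ for large $N$. Then the centered linear statistics converge jointly to a Gaussian vector. It is the sum of the vector of Theorem \ref{th:clt} and of an independent Gaussian vector, which is the limit of the centered Hermitian statistics $\frac1{4\pi}\int\Delta f(z)\log\det H_z\,d^2z$ in the sense of Section \ref{s:poly}.
\end{cor}

\begin{rmk}
a) The deformed single ring model $A+V\Sigma W^*$, with $\Sigma^{-1}$ bounded, is the case $T=V\Sigma V^*$, $U=VW^*$. The variance bound holds for every bounded $A$. The resolvent condition is automatic if $A$ is Hermitian or unitary.

b) The corollary applies to sums $V_1+\dots+V_l+U$. For $l=1$ this is the unitary case. For $l\ge2$, the limit of $A=V_1+\dots+V_l$ has spectrum $\{|z|\le\sqrt l\}$ \cite{HL}, and the resolvent is bounded outside this disc by strong convergence \cite{CM}. For $0<|z|<\sqrt l$, the limiting singular value distribution of $Y_z$ has positive density at $0$ \cite{BZ}, so $p(z)<1$.
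\end{rmk}

\section{Proof of Theorem \ref{th:var}}\label{s:var}

The constants $c,C>0$ may change from line to line. In this section they depend at most on $R$.

\subsection{Expected log-determinants}
Let $a,b$ be positive definite and let $V$ be Haar distributed. Put
\[
\Psi(a,b)=\E\log|\det(A_1+VB_1)|^2,\qquad\text{where }A_1^*A_1=a,\quad B_1^*B_1=b.
\]
This does not depend on the choice of $A_1,B_1$. Set
\[
D=a-b,\qquad H(s)=sa+(1-s)b,\qquad \psi(s)=\log\det H(s).
\]
Let $\E_s$ be the expectation over a complex Gaussian vector $x$ with covariance $H(s)^{-1}$, and let $q=x^*Dx$. After a congruence, $a$ and $b$ are diagonal, with entries $a_i,b_i$. Then
\[
q=\sum_id_i\cE_i,\qquad d_i=D_i/H_i(s),\qquad \partial_sd_i=-d_i^2,\qquad \E_sq=\psi'(s),
\]
where the $\cE_i$ are independent standard exponential variables. Below, $\delta(q)$ has its usual meaning as a surface measure on the cone $\{q=0\}$.

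\begin{propo}\label{p:exact}
We have $\displaystyle\Psi(a,b)=\log\det b+\int_0^1\E_s[q_+]\,ds$.
\end{propo}

\begin{proof}
Both sides are continuous and transform in the same way under congruence. So we may assume that $b=1$ and that $a=K^*K$ has simple spectrum. Let $\Phi(\ell)$ and $\tilde\Phi(\ell)$ be the two sides with $a$ replaced by $e^\ell a$. By Jensen's formula,
\begin{equation}\label{e:jensen}
\Phi(\ell)=\E\sum_j\log_+(e^\ell|\zeta_j|^2),
\end{equation}
where the $\zeta_j$ are the eigenvalues of $VK$. Both functions vanish near $-\infty$. The computations below show that both have absolutely continuous derivatives. It is therefore enough to compare second derivatives at a generic $\ell$, and by rescaling we take $\ell=0$.

A direct computation gives $\partial_\ell d_i=1+(1-2s)d_i-s(1-s)d_i^2$. The sign of $q$ is independent of $\sum\cE_i$, so
\[
\partial_\ell\E_s q_+=N\,\mathbb P_s(q>0)+\partial_s\big(s(1-s)\E_sq_+\big).
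\]
Hence $\tilde\Phi'=N\int_0^1\mathbb P_s(q>0)\,ds$. Differentiating once more,
\begin{equation}\label{e:second}
\tilde\Phi''(0)=N\int_0^1\E_s\Big[\delta(q)\big(x^*H(s)x-s(1-s)\,x^*DH(s)^{-1}Dx\big)\Big]ds .
\end{equation}

On the other hand, $\Phi''$ gives the mean density of the $\log|\zeta_j|^2$. Eigenvectors are the fixed points of $[x]\mapsto[VKx]$ on projective space, and $[VKx]$ is uniform for each $x$. The Kac--Rice formula gives, as in \cite{DS},
\[
\E\sum_jh(|\zeta_j|^2)=\int_{|x|=1}h(x^*ax)\ \E\big|\det\big(1-V'\tilde K_x/|Kx|\big)\big|^2dx .
\]
Here $dx$ is the uniform probability, $V'$ is Haar on $\mathrm U(N-1)$, and $\tilde K_x:\C^N/\C x\to\C^N/\C Kx$ is induced by $K$. Its Gram matrix is the restriction $\tilde a$ of $a-axx^*a/(x^*ax)$ to $x^\perp$.

Suppose $x^*ax=1$, that is, $q=0$. Expand the determinant in exterior powers and use Schur orthogonality, as in \cite{FK}. With $e_k$ the elementary symmetric functions, the inner expectation is
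\[
\sum_k\binom{N-1}k^{-1}e_k(\tilde a)=N\int_0^1\det\nolimits_{x^\perp}(1-s+s\tilde a)\,ds .
\]
The rank one determinant formula gives
\[
(1-s)\det\nolimits_{x^\perp}(1-s+s\tilde a)=\det H(s)\,\big(1-s\,x^*a^2H(s)^{-1}x\big).
\]
Since $a^2H(s)^{-1}=1+(2-s)D+(1-s)^2D^2H(s)^{-1}$ and $q=0$, we get
\[
\det\nolimits_{x^\perp}(1-s+s\tilde a)=\det H(s)\,\big(1-s(1-s)\,x^*DH(s)^{-1}Dx\big).
\]
Finally, the integrand in \eqref{e:second} is homogeneous of degree $0$. Under $\E_s$ the direction of $x$ has density $\det H(s)\,(x^*H(s)x)^{-N}$, and $x^*H(s)x=1$ for unit vectors on the cone. So $\Phi''(0)$ equals \eqref{e:second}.
\end{proof}

\begin{lem}\label{l:szego}
There is an absolute constant $C$ such that $0\le\Psi(a,b)-\max_{[0,1]}\psi\le C$.
\end{lem}

\begin{proof}
The function $\psi$ is concave. Let $p$ be a maximiser. Since $\max\psi=\psi(0)+\int_0^1(\E_sq)_+ds$,
\begin{equation}\label{e:excess}
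\Psi-\max\psi=\int_0^p\E_sq_-\,ds+\int_p^1\E_sq_+\,ds .
\end{equation}
By symmetry it suffices to bound the second integral, with $p<1$. Write $s=p+v$ and $\bar d_i=d_i(p)$, so that $\sum\bar d_i\le0$ and $d_i(s)=\bar d_i/(1+v\bar d_i)$. The function $I(v)=\psi(p)-\psi(p+v)$ is convex and vanishes at $0$. Moreover
\[
I(v)\ge\sum_i\big(v\bar d_i-\log(1+v\bar d_i)\big),\qquad \E_se^{vq}=e^{-I(v)} .
\]
As $\E_sq\le0$, we have
\begin{equation}\label{e:twobounds}
\E_sq_+\le\min\Big\{\Big(\sum_i d_i(s)^2\Big)^{1/2},\ \frac{e^{-I(v)}}v\Big\}.
\end{equation}
Let $v_1$ be the largest $v\le1-p$ with $I(v)\le1$. Then $v_1^2\sum\bar d_i^2\le C$, and $1+v\bar d_i\ge c$ on $[0,v_1]$. So the first bound integrates to at most $C$ on $[0,v_1]$. Beyond $v_1$ we have $I(v)\ge v/v_1$, and the second bound integrates to at most $1$.
\end{proof}

We have $\E\log|\det(X-z)|^2=\Psi(Y_zY_z^*,TT^*)$ and
\begin{equation}\label{e:girko}
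\Tr f(X)=\frac1{4\pi}\int\Delta f(z)\log|\det(X-z)|^2\,d^2z .
\end{equation}
So Lemma \ref{l:szego} proves Theorem \ref{th:var}(i).

Define Hermitian matrices $\Sigma_a,\Sigma_b$ by $d\Psi=\Tr(\Sigma_a\,da+\Sigma_b\,db)$, and put $\Sigma=\Sigma_a+\Sigma_b$.

\begin{lem}\label{l:sigma}
Suppose that $D$ is invertible, and let $\omega_s=\delta(q)\,x^*DH(s)^{-1}Dx$. Then
\begin{equation}\label{e:sigma}
\begin{aligned}
\Sigma_a&=\E_1[\one_{q>0}\,xx^*]+\int_0^1s\,\E_s[\omega_s\,xx^*]\,ds,\\
\Sigma_b&=\E_0[\one_{q<0}\,xx^*]+\int_0^1(1-s)\,\E_s[\omega_s\,xx^*]\,ds .
\end{aligned}
\end{equation}
Moreover $0\le\Sigma_a\le a^{-1}$, $0\le\Sigma_b\le b^{-1}$, and
\begin{equation}\label{e:traces}
\Tr(\Sigma_aa+\Sigma_bb)=N,\qquad \Tr\Sigma_aD\ge0\ge\Tr\Sigma_bD,\qquad \Tr\Sigma a\le N,\qquad\Tr\Sigma b\le N.
\end{equation}
\end{lem}

\begin{proof}
Take $a,b$ diagonal. By invariance under diagonal unitaries, $\Sigma_a$ and $\Sigma_b$ are diagonal too. Let $G_j(s)=\E_s[\cE_j\one_{q>0}]\in[0,1]$. Proposition \ref{p:exact} and the identity $\int_0^1a_jH_j^{-2}ds=1/b_j$ give
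\begin{equation}\label{e:G}
(\Sigma_a)_j=\int_0^1\frac{b_jG_j(s)}{H_j(s)^2}\,ds,\qquad(\Sigma_b)_j=\int_0^1\frac{a_j(1-G_j(s))}{H_j(s)^2}\,ds .
\end{equation}
Thus both are nonnegative and $a_j(\Sigma_a)_j+b_j(\Sigma_b)_j=1$. Now integrate by parts, using
\[
\frac{b_j}{H_j^2}=\partial_s\frac s{H_j},\qquad \frac{a_j}{H_j^2}=-\partial_s\frac{1-s}{H_j},\qquad G_j'=-\E_s[\omega_s\cE_j].
\]
This gives \eqref{e:sigma}. In particular $\Tr\Sigma_aD=\E_1q_+$ and $\Tr\Sigma_bD=-\E_0q_-$. The last two inequalities follow, since $\Tr\Sigma a=N+\Tr\Sigma_bD$ and $\Tr\Sigma b=N-\Tr\Sigma_aD$.
\end{proof}

\subsection{Smoothing}\label{s:smooth}
From now on Assumption \ref{a1} holds. Set
\[
K_z=T^{-1}Y_z,\qquad F_z(U)=\log|\det(K_z+U)|^2,\qquad \xi=\int\varphi(z)F_z\,d^2z ,
\]
where $\varphi$ is real, supported in $\DD$ and $|\varphi|\le1$. By \eqref{e:girko}, it is enough to study such variables $\xi$. We discard the null set of $z$ where $K_z$ or $K_z^*K_z-1$ is singular.

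The gradient of a function $F$ on $\mathrm U(N)$ is the Hermitian matrix defined by $\partial_\eps F(Ue^{i\eps h})|_{\eps=0}=\Tr(h\nabla F)$. For $0<r<1$, let
\[
Q_rF(U)=\E F(WU),\qquad W=(1+rV)^{-1}(r+V).
\]
The law of $W$ is Hua's Poisson kernel \cite{Hua}, with density proportional to $|\det(1-rW)|^{-2N}$. So $Q_rF$ is smooth in $(r,U)$, and $\E Q_rF=\E F$.

Write $K=K_z$. We have $(1+rV)(K+WU)=(K+rU)+V(rK+U)$ and $\E\log|\det(1+rV)|=0$. Hence
\begin{equation}\label{e:QF}
Q_rF_z=\Psi(a,b),\qquad a=(K+rU)^*(K+rU),\qquad b=(rK+U)^*(rK+U).
\end{equation}
The difference $D=(1-r^2)(K^*K-1)$ does not depend on $U$. Let $\Sigma_z$ be the corresponding matrix $\Sigma$.

\begin{lem}\label{l:grad}
We have $\E\Tr\Sigma_z\le N/(1-r^2)$ and
\[
\nabla Q_rF_z=-2r\im(\Sigma_zK^*U)=-2\im(rg^a_z+g^b_z),
\]
where $g_z^a=\Sigma_a(K+rU)^*U$ and $g_z^b=\Sigma_b(rK+U)^*U$.
\end{lem}

\begin{proof}
Both $a$ and $b$ depend on $U$ only through the term $r(K^*U+U^*K)$. This gives the first expression for the gradient. The matrices $r\Sigma_zK^*U$ and $rg^a_z+g^b_z$ differ by a Hermitian matrix, which gives the second. Next,
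\[
r\partial_ra=a-(1-r^2)-\frac D{1-r^2},\qquad r\partial_rb=b-(1-r^2)+\frac{r^2D}{1-r^2}.
\]
By \eqref{e:traces}, $r\partial_rQ_rF_z\le N-(1-r^2)\Tr\Sigma_z$. The left side has mean zero.
\end{proof}

The main estimate improves the resulting bound $N/(1-r)$ by a power.

\begin{propo}\label{p:key}
For $r\in[\frac12,1)$ and $t=1-r$, we have $\E\|\nabla Q_r\xi\|_{\HS}^2\le CNt^{c-1}$.
\end{propo}

\subsection{Proof of Proposition \ref{p:key}}
We treat $g^a$ and $g^b$ together. Let $g_z=g^a_z$ and $(\alpha,\beta)=(1,r)$, or $g_z=g^b_z$ and $(\alpha,\beta)=(r,1)$. Put $L_z=\alpha K_z+\beta U$. Lemmas \ref{l:sigma} and \ref{l:grad} give
\begin{equation}\label{e:facts}
g_zg_z^*\le\Sigma_z,\qquad g_zg_z^*\le(L_z^*L_z)^{-1},\qquad\Tr\Sigma_zL_z^*L_z\le N,\qquad\E\Tr\Sigma_z\le N/t .
\end{equation}
We must bound $\E\|G\|^2_{\HS}$, where $G=\int\varphi(z)g_z\,d^2z$. By \eqref{e:facts} we may assume $\theta:=\sqrt t\le1/16$.

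For $\eta>0$ let
\[
\Pi_\eta=\eta^2(L_z^*L_z+\eta^2)^{-1},\qquad\Pi'_\eta=\eta^2(L_zL_z^*+\eta^2)^{-1}.
\]
Put $\eta_0^2=\sqrt\theta/N$. Let $\eta_-(U)$ be the smallest $\eta\ge\eta_0$ such that $\Tr\Pi_\eta\le N\eta^2/\theta$. Define $\eta_+(U)$ in the same way, with $N\eta^2/(2\theta)$ on the right. Then $\eta_-^2\le\eta_+^2\le\sqrt\theta$. Write $\Pi^z=\Pi_{\eta_-}$.

By the second inequality in \eqref{e:facts},
\[
\|(1-\Pi^z)g_z\|_{\HS}^2\le\Tr(L_z^*L_z+\eta_-^2)^{-1}\le N/\theta .
\]
Split $G=G_1+G_2$, with $G_1=\int\varphi\,\Pi^zg_z$. Then $\|G\|_{\HS}^2\le2|\Tr G_1^*G|+\|G_2\|^2_{\HS}$. Also $\|\Pi^zg_w\|^2_{\HS}\le\Tr\Pi^z\Sigma_w$. By Cauchy--Schwarz,
\[
\E\|G\|_{\HS}^2\le C\Big(\frac Nt\iint_{\DD^2}\E\Tr(\Pi^z\Sigma_w)\,d^2z\,d^2w\Big)^{1/2}+\frac{CN}\theta .
\]
So it suffices to prove, for each fixed $w$, that
\begin{equation}\label{e:goal}
\int_\DD\E\Tr(\Pi^z\Sigma_w)\,d^2z\le CNt^{c-1}.
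\end{equation}

\subsubsection*{Freezing an approximate eigenvector}
By \eqref{e:sigma}, we can write
\[
\Sigma_w=\int xx^*\,\mathfrak w(s,x,U)\,d\sigma(s,x),
\]
where $\sigma$ is a positive measure that does not depend on $U$. The weight $\mathfrak w\ge0$ is $e^{-x^*H(s)x}$ times either $\det H(s)$ or $x^*D\operatorname{adj}(H(s))Dx$.

Let $\bP$ be the finite measure $|x|^2\mathfrak w\,d\sigma\,dU$. From now on, $x$ denotes the normalised vector, and $u=Ux$. By \eqref{e:facts},
\begin{equation}\label{e:P}
\bP(1)\le N/t,\qquad\int|L_wx|^2d\bP\le N,\qquad\E\Tr(\Pi^z\Sigma_w)=\int x^*\Pi^zx\,d\bP .
\end{equation}

The weight has the following property. Let $E\subset x^\perp$ be a plane, and replace $U$ by $U\gamma$ with $\gamma\in\mathrm U(E)\subset\mathrm U(N)$. Then $x^*H(s)x$ does not change, and $H(s)$ changes by a matrix of rank at most $4$. So $\mathfrak w(s,x,U\gamma)$ is a nonnegative polynomial of bounded degree in $(\gamma,\bar\gamma)$. By Lemma \ref{l:polyn}(a),
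\begin{equation}\label{e:weight}
\sup_{\gamma\in\mathrm U(E)}\mathfrak w(s,x,U\gamma)\le C\int_{\mathrm U(E)}\mathfrak w(s,x,U\gamma)\,d\gamma .
\end{equation}

Let $X'=A+(\beta/\alpha)TU$, so that $X'-z=TL_z/\alpha$. For any $v\in\C^N$,
\[
x^*(X'-z)v=(w-z)x^*v+\big(x^*(X'-w)x\big)x^*v+x^*AP_x^\perp v+\tfrac\beta\alpha\,x^*TP_u^\perp Uv ,
\]
where $P^\perp_x$ and $P_u^\perp$ project onto $x^\perp$ and $u^\perp$.

Choose unit vectors $e_1\perp x$ and $e_2'\perp u$, depending only on $(x,u)$, such that $P_x^\perp A^*x\in\C e_1$ and $P_u^\perp T^*x\in\C e_2'$. Put $e_2=U^*e_2'$. Apply the identity above to $v=(\Pi^z)^{1/2}v_0$, for all unit vectors $v_0$. Since $|L_zv|\le\eta_-$, we get
\begin{equation}\label{e:elim}
|z-w|^2\,x^*\Pi^zx\le C\big(\sqrt\theta+|L_wx|^2+e_1^*\Pi^ze_1+e_2^*\Pi^ze_2\big).
\end{equation}

It remains to show that the last two terms are small. We first check that $\Pi'_\eta$ cannot be carried by the frozen direction $u$ alone.

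\begin{lem}\label{l:left}
There is $z_0=z_0(U,u)$ such that, for all $z\in\DD$ and $\eta>0$,
\[
|z-z_0|^2\Tr\Pi_\eta\le C\big(\eta^2+\Tr P_u^\perp\Pi'_\eta\big).
\]
\end{lem}

\begin{proof}
The matrix $X''=T^{-1}AT+(\beta/\alpha)UT$ is bounded by Assumption \ref{a1}, and $X''-z=L_zT/\alpha$. Let $z_0=u^*X''u$, $m=u^*\Pi'_\eta u$ and $m'=\Tr P_u^\perp\Pi'_\eta$. Then
\[
\Pi'_\eta u=mu+P_u^\perp\Pi'_\eta u,\qquad|P_u^\perp\Pi'_\eta u|^2\le mm',\qquad|L_z^*\Pi_\eta'u|^2\le\eta^2m .
\]
Apply $u^*(X''-z)^*$ to the first identity. This gives $m|z-z_0|\le C(\eta\sqrt m+\sqrt{mm'})$. Since $\Tr\Pi_\eta=m+m'$, the lemma follows.
\end{proof}

\begin{lem}\label{l:deloc}
For $e\in\{e_1,e_2\}$, we have $\int_\DD\int e^*\Pi^ze\,d\bP\,d^2z\le C\theta^c\,\bP(1)$.
\end{lem}

\begin{proof}
Fix $z$ and $\delta\in(0,1)$. Given $(s,x,U)$, draw a uniform unit vector $y\perp x,e$, and let $E=\operatorname{span}(e,y)$.

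Suppose for a moment that $U$ is Haar distributed, conditioned on $Ux=u$. If $e=e_1$, then $E$ is independent of $U$. If $e=e_2$, then $UE$ is independent of $U$. In both cases, given $E$ and the orbit $U\,\mathrm U(E)$, the matrix $U$ is uniform on this orbit. By \eqref{e:weight}, its conditional density under $\bP$ is therefore at most $C$.

Let $\bar\eta$ be the supremum of $\eta_-$ over the orbit. By interlacing, a rank two perturbation of $L_z$ changes $\Tr\Pi_\eta$ by at most $2$. Since $N\eta_0^2/(2\theta)\ge2$, it follows that
\[
\eta_-(U)\le\bar\eta\le\eta_+(U).
\]

For a matrix $\gamma$ acting on $E$, extended by the identity, let
\[
P(\gamma)=\det(L_\gamma^*L_\gamma+\bar\eta^2),\qquad L_\gamma=\alpha K_z+\beta U\gamma .
\]
By Cauchy--Binet, $P$ is a sum of squared moduli of holomorphic polynomials of degree at most $2$. For a unit vector $v\in E$, the rank one update formula reads
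\[
\frac{P(1+ve^*)}{P(1)}=\big|1+\beta e^*(L_z^*L_z+\bar\eta^2)^{-1}L_z^*Uv\big|^2+\beta^2(e^*\Pi_{\bar\eta}e)\,(Uv)^*(L_zL_z^*+\bar\eta^2)^{-1}Uv .
\]
As $\bar\eta$ is constant on the orbit, Lemma \ref{l:polyn}(a) shows that $P(1)\ge\delta\int_{\mathrm U(E)}P$ outside a set of $\bP$-measure $C\delta^c\bP(1)$. On this event, Lemma \ref{l:polyn}(b) bounds the ratio above by $C/\delta$. Take $v=e$ and $v=y$, and use monotonicity in $\eta$. We obtain
\[
(e^*\Pi^ze)\,\big((Ue)^*\Pi'_{\eta_+}Ue+(Uy)^*\Pi'_{\eta_+}Uy\big)\le C\eta_+^2/\delta .
\]

The matrix $\Pi'_{\eta_+}$ does not depend on $y$. By Lemma \ref{l:polyn}(c), the second factor is at least $\delta N^{-1}\Tr P_u^\perp\Pi'_{\eta_+}$, outside another set of measure $C\delta^c\bP(1)$. Lemma \ref{l:left} and $e^*\Pi^ze\le1$ then give
\[
(e^*\Pi^ze)\Tr\Pi_{\eta_+}\le\frac{CN\eta_+^2}{\delta^2|z-z_0|^2}.
\]
If $\eta_+>\eta_0$, then $\Tr\Pi_{\eta_+}=N\eta_+^2/(2\theta)$. If $\eta_+=\eta_0$, then $N\eta_+^2=\sqrt\theta$, and we use $\Tr\Pi_{\eta_+}\ge e^*\Pi^ze$. In both cases
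\[
e^*\Pi^ze\le\frac{C\theta^{1/4}}{\delta|z-z_0|}.
\]
Take $\delta=\theta^{1/8}$ and integrate in $z$, bounding $e^*\Pi^ze$ by $1$ on the exceptional sets.
\end{proof}

We now use $x^*\Pi^zx\le1$ when $|z-w|\le\rho$, and \eqref{e:elim} otherwise. By \eqref{e:P} and Lemma \ref{l:deloc}, the left side of \eqref{e:goal} is at most
\[
C\,\frac Nt\,\big(\rho^2+\rho^{-2}(\theta^c+t)\big).
\]
Taking for $\rho$ a small power of $t$ proves \eqref{e:goal}, and hence Proposition \ref{p:key}.\qed

\subsection{Summing over frequencies}
Let $\xi=\sum_\nu\xi_\nu$ be the Peter--Weyl decomposition, indexed by highest weights $\nu_1\ge\dots\ge\nu_N$. Write $\langle\nu\rangle=\sum\nu_i$ and $|\nu|=\sum|\nu_i|$, and let $\cc(\nu)$ be the Casimir eigenvalue.

Consider the $\nu$ with $|\langle\nu\rangle|\le N/2$ and $2^j\le\cc(\nu)/N<2^{j+1}$, for some $j\ge0$. Take $t=c\,2^{-j}$ with $c$ small. By Lemma \ref{l:fourier}(b), $Q_{1-t}$ multiplies each of these components by at least $1/2$. By Lemma \ref{l:fourier}(a) and Proposition \ref{p:key}, their total squared norm is at most
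\[
\frac4{2^jN}\,\E\|\nabla Q_{1-t}\xi\|_{\HS}^2\le C2^{-cj}.
\]
Since $\cc(\nu)\ge N\max(1,|\nu|/6)$ for these weights, we get, for every $n\ge1$,
\begin{equation}\label{e:tail}
\sum_{|\nu|\ge n,\ |\langle\nu\rangle|\le N/2}\|\xi_\nu\|_2^2\le Cn^{-c}.
\end{equation}

For a unit vector $y$, the function $\omega\mapsto F_z(U(1+(e^{i\omega}-1)yy^*))$ has the form $\log|c_0+c_1e^{i\omega}|^2$. Its variance on the circle is at most $\pi^2/3$. By Lemma \ref{l:fourier}(c), the components with $|\langle\nu\rangle|>N/2$ have total squared norm at most $C$. Together with \eqref{e:tail} for $n=1$, this gives $\Var\xi\le C$ and proves Theorem \ref{th:var}(ii).\qed

\section{Proof of Theorem \ref{th:clt}}\label{s:clt}

Let $P_d$ be the projection onto the components with $|\nu|=d$. We shall show:
\begin{itemize}
\item[\textbf{a)}] $\xi-\E\xi$ is approximated by $\sum_{1\le d\le n}P_d\xi$, for $n$ large and fixed;
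\item[\textbf{b)}] each $P_dF_z$ is asymptotically a trace of a polynomial in $U$, $U^*$ and deterministic matrices;
\item[\textbf{c)}] these traces produce the covariance \eqref{e:C}.
\end{itemize}
When $z$ is fixed, constants may depend on it.

\subsection{Preliminaries}
\begin{lem}\label{l:reg}
For almost every $z$, the function $m_z$ is well defined, continuous and strictly decreasing. Under Assumption \ref{a3}, almost every $z$ is \emph{regular}, in the following sense. Put $p=p(z)$, $K=K_z$ and $\psi_0(s)=\log\det(sK^*K+1-s)$. Then for large $N$,
\begin{gather}
pK^*K+1-p\ge c(1+K^*K),\qquad\Tr\big((K^*K-1)(K^*K+1)^{-1}\big)^2\ge cN,\label{e:reg}\\
\psi_0(p)\ge\max\psi_0-o(N).\label{e:reg2}
\end{gather}
Moreover $\Lambda_z,M_z,M_z'$ are bounded, and they converge in $*$-distribution, jointly over finitely many regular points.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the limit of $A$, in a von Neumann algebra with a faithful trace. The kernel projections of $(\mathfrak a-z)^*$, for distinct $z$, have traces that sum to at most $1$. So this kernel is trivial for all but countably many $z$. We also exclude the set where $\tau(Y_zY_z^*-TT^*)=0$, which is contained in a circle.

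Suppose that $H=H_z(s)\ge c(Y_zY_z^*+TT^*)$. This holds for $0<s<1$, and for $s=p$ by Assumption \ref{a3}. It is equivalent to the first inequality in \eqref{e:reg} when $s=p$. For $Z,Z'\in\{Y_z,T\}$, the matrix $Z^*H^{-1}Z'$ is then bounded, and
\[
\tr\big|Z^*\big(H^{-1}-(H+\eps)^{-1}\big)Z'\big|^2\le C\tr\big(\eps(cY_zY_z^*+\eps)^{-1}\big).
\]
The right side vanishes as $N\to\infty$ and then $\eps\to0$. This proves the convergence statements, including $\psi_0'(s)/N\to m_z(s)$.

Next, for all $s$,
\[
-\psi_0''(s)\ge\Tr\big((Y_zY_z^*-TT^*)(Y_zY_z^*+TT^*)^{-1}\big)^2\ge cN\big(\tr(Y_zY_z^*-TT^*)\big)^2\ge cN .
\]
The second expression is the trace in \eqref{e:reg}. Also $|\psi_0''|\le CN$ near $p$ and on compact subsets of $(0,1)$. This gives the properties of $m_z$, and \eqref{e:reg2} follows by concavity.
\end{proof}

\begin{lem}\label{l:conc}
For all $c,\delta>0$ there is $\eps>0$ such that the following holds for large $N$. Suppose that $p\in[0,1]$ and
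\[
H(p)\ge c(a+b),\qquad\Tr(D(a+b)^{-1})^2\ge cN,\qquad\psi(p)\ge\max\psi-\eps N .
\]
Then $\Sigma_a-pH(p)^{-1}$ and $\Sigma_b-(1-p)H(p)^{-1}$ lie between $-\delta(a+b)^{-1}$ and $\delta(a+b)^{-1}$.
\end{lem}

\begin{proof}
Take $a,b$ diagonal with $a_i+b_i=1$. By \eqref{e:G}, the $j$-th entry of either difference is bounded in modulus by
\[
\int_0^1\frac{|G_j(s)-\one_{s<p}|}{H_j(s)^2}\,ds .
\]
The range $|s-p|\le\eps^{1/4}$ contributes at most $C\eps^{1/4}$. For other $s$,
\[
\frac{|G_j(s)-\one_{s<p}|}{H_j(s)^2}\le\frac{\E_s[\cE_je^{(s-p)q}]}{H_j(s)^2}=\frac1{H_j(p)^2}\prod_{i\ne j}\frac{H_i(s)}{H_i(p)}\le Ce^{(s-p)\psi'(p)-c'N(s-p)^2}.
\]
We used $\log(1+v)\le v-c'v^2$ on $(-1,1/c]$. Compare $\psi(p)$ with the value of $\psi$ at distance $\sqrt\eps$ from $p$ in the direction of $s$. This gives $(s-p)\psi'(p)\le C\sqrt\eps\,N|s-p|$. For small $\eps$, the last bound is therefore at most $Ce^{-c''N\sqrt\eps}$.
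\end{proof}

\subsection{Proof of a): tails of the expansion}
The estimate \eqref{e:tail} leaves out the weights with $|\langle\nu\rangle|>N/2$. We remove them by averaging over a small phase. Let $k$ be a Jackson kernel: an even nonnegative trigonometric polynomial of degree at most $N/2$, with total mass $1$ and second moment $O(N^{-2})$. Put
\[
JF(U)=\int F(e^{i\omega}U)k(\omega)\,d\omega .
\]
The operator $J$ multiplies the component $\nu$ by $\hat k(\langle\nu\rangle)$. This number has modulus at most $1$, vanishes if $|\langle\nu\rangle|>N/2$, and tends to $1$ if $|\nu|$ is bounded.

\begin{lem}\label{l:phase}
We have $\E|F_z-JF_z|\le C$ uniformly in $z$, and $\E|F_z-JF_z|\to0$ for regular $z$.
\end{lem}

\begin{proof}
Let $\zeta_j$ be the eigenvalues of $U^*K_z$, and let $\rho_j=\min(|\zeta_j|,|\zeta_j|^{-1})$. Up to a constant, $\omega\mapsto F_z(e^{i\omega}U)$ is a sum of translates of the functions $\log|1-\rho_je^{i\omega}|^2$. The second difference of such a function, with step $h$, has $L^1$ norm at most $C\min(|h|,h^2/(1-\rho_j))$. Hence
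\[
\E|F_z-JF_z|\le\frac CN\,\E\sum_j\min\Big(1,\frac1{N(1-\rho_j)}\Big).
\]
It remains to show, for $\delta=N^{-1/2}$, that on average only $o(N)$ eigenvalues satisfy $|\log|\zeta_j|^2|<\delta$. By \eqref{e:jensen} and convexity, this average is at most
\[
\delta^{-1}\big(\Phi(2\delta)-\Phi(\delta)-\Phi(-\delta)+\Phi(-2\delta)\big),\qquad\Phi(\ell)=\Psi(e^\ell K^*K,1).
\]
By Lemma \ref{l:szego}, $\Phi(\ell)$ is within $C$ of $\Phi_0(\ell)=\max_s\log\det(se^\ell K^*K+1-s)$. If $s(\ell)$ denotes the maximiser, then $\Phi_0'(\ell)=Ns(\ell)$. The function being maximised is $N$-Lipschitz in $\ell$, and its second derivative in $s$ is at most $-cN$ at $\ell=0$. So $|s(\ell)-s(0)|\le C\sqrt{|\ell|}$. The average count is thus at most $CN\sqrt\delta+C/\delta=o(N)$.
\end{proof}

By dominated convergence, $\E|\xi-J\xi|\to0$. Applying \eqref{e:tail} to $J\xi$, we get
\begin{equation}\label{e:cut}
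\limsup_{N\to\infty}\E\Big|\xi-\E\xi-\sum_{d=1}^nP_d\xi\Big|\le Cn^{-c}.
\end{equation}

\subsection{Proof of b): the components of fixed degree}
Fix a regular $z$ and put $p=p(z)$. Let
\[
S=(pK^*K+1-p)^{-1},\qquad S'=(pKK^*+1-p)^{-1}.
\]
Then $\Lambda_z=KS$, $M_z=(1-p)(K^*K-1)S$ and $M_z'=-p(KK^*-1)S'$. Define
\[
\kappa_z=\sqrt{p(1-p)}\,(K^*K-1)S,\qquad\kappa_z'=\sqrt{p(1-p)}\,(KK^*-1)S',
\]
\[
\bK_z=\begin{pmatrix}\Lambda_z&-\kappa_z'\\\kappa_z&\Lambda_z^*\end{pmatrix},\qquad
\bU=\begin{pmatrix}U&0\\0&U^*\end{pmatrix},\qquad
Z_d(z)=\frac{(-1)^{d-1}}d\Tr(\bU^*\bK_z)^d .
\]
The matrix $\bK_z$ is bounded. The definition of $p$ gives $\tau(\kappa_z)=\tau(\kappa'_z)=0$. So $Z_d(z)$ is a sum of traces of reduced words, in the sense of Proposition \ref{p:mss}.

\begin{lem}\label{l:ihara}
For $a,b$ as in \eqref{e:QF}, we have $\det(1+r\bU^*\bK_z)=\det S\,\det\big(pa+(1-p)b\big)$.
\end{lem}

\begin{proof}
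By continuity we may assume $0<p<1$. Put $\gamma=\sqrt{(1-p)/p}$. One checks block by block that
\[
\bU+r\bK_z=\begin{pmatrix}U&r/\gamma\\r\gamma&U^*\end{pmatrix}+r\begin{pmatrix}K\\-\gamma\end{pmatrix}S\begin{pmatrix}1&-K^*/\gamma\end{pmatrix}.
\]
The first matrix on the right has determinant $(1-r^2)^N$. Its inverse is
\[
\frac1{1-r^2}\begin{pmatrix}U^*&-r/\gamma\\-r\gamma&U\end{pmatrix}.
\]
By Sylvester's identity,
\[
\det(\bU+r\bK_z)=\det S\,\det\big((1-r^2)S^{-1}+r(U^*K+K^*U)+r^2(1+K^*K)\big).
\]
The last matrix is $pa+(1-p)b$, and $\det\bU=1$.
\end{proof}

\begin{propo}\label{p:low}
For regular $z$ and $d\ge1$, we have $\|P_dF_z-(Z_d(z)-\E Z_d(z))\|_2\to0$. Moreover $\|P_dF_z\|_2\le C_d$ for large $N$, uniformly in $z$.
\end{propo}

\begin{proof}
By Lemma \ref{l:grad}, \eqref{e:facts} and the Poincar\'e inequality of Lemma \ref{l:fourier}(a), $\Var Q_{1/2}F_z\le C$ uniformly in $z$. The second claim follows from Lemma \ref{l:fourier}(b).

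Now fix $r>0$ small, depending on $z$. Let $a,b$ be as in \eqref{e:QF}, and let $\psi$ be the associated function. By Lemma \ref{l:ihara},
\begin{equation}\label{e:series}
\psi(p)=\psi_0(p)+\sum_{n\ge1}r^nZ_n(z).
\end{equation}
Here $|Z_n|\le NC^n$ and $\E Z_n=o(N)$. The Poincar\'e inequality gives $\Var Z_n\le C^n$. The $Z_n$ are real, since \eqref{e:series} is real for all small $r$.

By Lemma \ref{l:szego}, used twice,
\[
\E\max\psi\le\E Q_rF_z=\Psi(K^*K,1)\le\max\psi_0+C .
\]
With \eqref{e:reg2} and \eqref{e:series}, this shows that $\E[\max\psi-\psi(p)]=o(N)$.

For small $r$, \eqref{e:reg} shows that both $a+b$ and $H(p)$ are comparable to $1+K^*K$, uniformly in $U$. So the hypotheses of Lemma \ref{l:conc} hold with probability tending to one, for every $\eps$. It follows that the matrix
\[
\nabla\big(Q_rF_z-\psi(p)\big)=-2r\im\big((\Sigma_z-H(p)^{-1})K^*U\big)
\]
tends to $0$ in operator norm, in probability. Its squared Hilbert--Schmidt norm is at most $CN$ for every $U$. Indeed $\|\nabla Q_rF_z\|^2_{\HS}\le C\Tr\Sigma_z$, and $\Tr\Sigma_z(a+b)\le2N$. The Poincar\'e inequality now gives $\Var(Q_rF_z-\psi(p))\to0$.

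Apply $P_d$ and use Lemma \ref{l:fourier}(b). For every small $r$,
\[
\Big\|r^dP_dF_z-\sum_{n\ge1}r^nP_dZ_n(z)\Big\|_2\to0 .
\]
This is a power series in $r$ with values in $L^2$, and its coefficients are bounded by $C^n$ uniformly in $N$. So each coefficient tends to $0$. Thus $P_dF_z-P_dZ_d\to0$, and $P_dZ_n\to0$ for $n\ne d$.

Finally, $Z_d$ is a polynomial of degree $d$ in $(U,\bar U)$, so $Z_d-\E Z_d=\sum_{1\le n\le d}P_nZ_d$. Only the term $n=d$ survives in the limit.
\end{proof}

\subsection{Proof of c): the limit covariance}\label{s:cov}
For regular $z,w$, let
\[
\Theta(z,w)=\begin{pmatrix}\tau(\Lambda_z\Lambda_w^*)&\tau(\kappa'_z\kappa'_w)\\\tau(\kappa_z\kappa_w)&\tau(\Lambda_z^*\Lambda_w)\end{pmatrix}.
\]
Since $\tau(\kappa_z\kappa_w)\tau(\kappa'_z\kappa'_w)=\tau(M_zM_w)\tau(M'_zM'_w)$, we have $\mathcal C=-\log\det(1-\Theta)$.

A direct computation gives $\Lambda_z^*\Lambda_z+\kappa_z^2=1+(1-2p)(K^*K-1)S$. By the definition of $p$, the limit trace of this matrix is at most $1$. The same holds for $\Lambda_z\Lambda_z^*+\kappa_z'^2$. By Cauchy--Schwarz, each row of $\Theta$ has $\ell^1$ norm at most $1$. So the eigenvalues of $\Theta$ lie in the closed unit disc.

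By Propositions \ref{p:low} and \ref{p:mss}, the variables $P_dF_z$ are asymptotically jointly Gaussian, for finitely many $d$ and regular $z$. Moreover
\[
\E[P_dF_z\,P_{d'}F_w]\to\one_{d=d'}\,\frac1d\Tr\Theta(z,w)^d .
\]
To integrate in $z$, draw $z_1,\dots,z_l$ independently and uniformly in $\DD$. The sum $|\DD|\,l^{-1}\sum_i\varphi(z_i)P_dF_{z_i}$ approximates $P_d\xi$ with mean square error at most $C_d/l$, uniformly in large $N$. Let $N\to\infty$ and then $l\to\infty$. We find that the $P_d\xi$ converge to independent centered Gaussian variables, with variances
\[
\sigma_d=\lim_N\|P_d\xi\|_2^2=\iint\varphi(z)\varphi(w)\,\frac1d\Tr\Theta(z,w)^d\,d^2z\,d^2w .
\]
Since $\Var\xi\le C$, we have $\sum_d\sigma_d\le C$. By \eqref{e:cut}, $\xi-\E\xi$ converges to a centered Gaussian variable with variance
\[
\sum_d\sigma_d=\lim_{r\uparrow1}\ -\iint\varphi(z)\varphi(w)\log\det(1-r\Theta(z,w))\,d^2z\,d^2w .
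\]

The determinant is positive for $r<1$, and $r|1-\zeta|\le|1-r\zeta|\le2$ when $|\zeta|\le1$. Hence
\[
-\log4\le-\log\det(1-r\Theta)\le\mathcal C-2\log r .
\]
Taking $\varphi=\one_\DD$, Fatou's lemma shows that $\mathcal C$ is integrable. For general $\varphi$, dominated convergence identifies the variance as $\iint\varphi(z)\varphi(w)\,\mathcal C(z,w)$. The theorem follows from \eqref{e:girko} and the Cram\'er--Wold device.\qed

\section{Proofs of the corollaries}\label{s:cor}

\subsection{Proof of Corollary \ref{c:mean}}
By Lemma \ref{l:szego} and dominated convergence, it suffices to show that \eqref{e:excess}, for $(a,b)=(K_z^*K_z,1)$, tends to $\frac12\one_\Omega(z)$ for almost every $z$. Let $z$ be regular and let $p_N$ maximise $\psi_0$. Then $p_N\to p(z)$ by strong concavity, and the numbers $\bar d_i=d_i(p_N)$ are bounded. Put $\varsigma^2=\sum\bar d_i^2$, which is of order $N$.

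Let $z\in\Omega$ and $s=p_N+v/\varsigma$, with $v>0$ fixed. By the classical central limit theorem, $q/\varsigma$ converges to $\mathcal N-v$, where $\mathcal N$ is standard normal. The bound \eqref{e:twobounds} provides domination, since $I(v/\varsigma)\ge cv^2$. So the second integral in \eqref{e:excess} tends to $\int_0^\infty\E(\mathcal N-v)_+dv=\frac14$. The same holds for the first.

If $z\notin\Omega$, the hypothesis gives $p_N=p(z)$ for large $N$, and $I(v)\ge cNv$. Use the first bound in \eqref{e:twobounds} for $v\le N^{-2/3}$ and the second one beyond. This shows that \eqref{e:excess} tends to $0$.\qed

\subsection{Proof of Corollary \ref{c:poly}}\label{s:poly}
Given $\mathbf V=(V_1,\dots,V_l)$, Assumption \ref{a1} holds with a deterministic $R$. So the conditional variance is bounded. With $a=Y_zY_z^*$ and $b=TT^*$, the conditional mean is
\[
\E[\Tr f(X)\mid\mathbf V]=\frac1{4\pi}\int\Delta f(z)\,\Psi(a,b)\,d^2z .
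\]
We have $d\Psi=2\operatorname{Re}\Tr(\Sigma_aY_z\,dA^*+\Sigma_bT\,dT^*)$. By Lemma \ref{l:sigma} and the bound on $T^{-1}$,
\[
\|\Sigma_aY_z\|_{\HS}^2\le\Tr\Sigma_a\le C\Tr\Sigma_ab\le CN,\qquad\|\Sigma_bT\|^2_{\HS}\le\Tr b^{-1}\le CN .
\]
So $\Psi(a,b)$ is a $C\sqrt N$-Lipschitz function of $\mathbf V$, uniformly in $z\in\DD$. The Poincar\'e inequality bounds its variance by $C$, which proves the first claim.

Under the additional hypotheses, normalised traces of polynomials have variance $O(N^{-2})$. So Assumption \ref{a2} holds almost surely, with a deterministic limit. By Fubini's theorem, Assumption \ref{a3} holds almost surely too. Theorem \ref{th:clt} therefore applies conditionally on $\mathbf V$, with a deterministic covariance. It remains to prove that the conditional mean has Gaussian fluctuations. The two limits are then independent, as one sees on characteristic functions.

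For almost every $z$, with probability tending to one, the spectrum of $H_z$ lies in a fixed compact interval $\mathcal I_z\subset(0,\infty)$ and Lemma \ref{l:conc} applies. Let $\chi$ be a polynomial whose derivative is within $\eps$ of $1/x$ on $\mathcal I_z$. On that event, the gradient in $\mathbf V$ of $\Psi(a,b)-\Tr\chi(H_z)$ has norm at most $(C\eps+o(1))\sqrt N$. Off that event, its norm is $O(\sqrt N)$. Hence
\[
\limsup_N\Var\big(\Psi(a,b)-\Tr\chi(H_z)\big)\le C\eps^2 .
\]
In this sense $\Psi(a,b)$ has the fluctuations of $\log\det H_z$. The traces $\Tr\chi(H_z)$ are asymptotically jointly Gaussian by Proposition \ref{p:mss}, and so the variables $\Psi(a,b)$ are too. Their variances are uniformly bounded, so we can integrate in $z$ as in Section \ref{s:cov}.\qed

\appendix
\section{}

\subsection{Fourier analysis on the unitary group}
The Casimir eigenvalue of the highest weight $\nu$ is
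\[
\cc(\nu)=\sum_i\nu_i^2+\sum_{i<j}(\nu_i-\nu_j).
\]
The law of $W$ is invariant under conjugation and inversion. So $Q_r$ acts on the component $\nu$ by the real number $q_r(\nu)=\E\chi_\nu(W)/\chi_\nu(1)$, where $\chi_\nu$ is the character.

\begin{lem}\label{l:fourier}
\textup{(a)} We have $\E\|\nabla\xi\|_{\HS}^2=\sum_\nu\cc(\nu)\|\xi_\nu\|_2^2$, and $\cc(\nu)\ge N$ for $\nu\ne0$. In particular $\Var\xi\le N^{-1}\E\|\nabla\xi\|^2_{\HS}$. If $|\langle\nu\rangle|\le N/2$, then $\cc(\nu)\ge N|\nu|/6$.

\textup{(b)} If $|\langle\nu\rangle|\le N/2$ and $r\ge\frac12$, then $1-q_r(\nu)\le C(1-r)\cc(\nu)/N$. For fixed $r$ and $d$, $q_r(\nu)\to r^d$ uniformly over $|\nu|=d$.

\textup{(c)} For a uniform unit vector $y$ and a uniform angle $\omega$,
\[
\sum_{|\langle\nu\rangle|>N/2}\|\xi_\nu\|_2^2\le3\,\E_{U,y}\Var_\omega\,\xi\big(U(1+(e^{i\omega}-1)yy^*)\big).
\]
\end{lem}

\begin{proof}
(a) Only the last claim needs a proof. Let $m$ be an integer median of the $\nu_i$. Then $\cc(\nu)\ge\frac N2\sum|\nu_i-m|$. If $m\ne0$, then $\sum|\nu_i-m|\ge|Nm-\langle\nu\rangle|\ge N|m|/2$. So in all cases $|\nu|\le3\sum|\nu_i-m|$.

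(b) Write $W=e^{ih}$, with the spectrum of $h$ in $[-\pi,\pi]$. The eigenvalues of $W$ are M\"obius images of those of $V$. Their mean density is $N$ times the Poisson kernel of the disc, so $\E\Tr h^2\le CN(1-r)$. They form a determinantal process and $\E\Tr h=0$, so $\E(\Tr h)^2\le\E\Tr h^2$.

In the representation $\nu$, the normalised trace of the square of the image of $h$ is at most
\[
\frac{\cc(\nu)}{N^2-1}\Tr h^2+\frac{\langle\nu\rangle^2}{N^2}(\Tr h)^2 .
\]
By (a), $\langle\nu\rangle^2\le N|\nu|/2\le3\cc(\nu)$. The first claim follows from $1-\cos v\le v^2/2$.

For fixed $d=|\nu|$, the character is a polynomial in the $\Tr W^k$, $k\in\mathbb Z$, with coefficients independent of large $N$ \cite{Ko}. Its only monomial with $d$ factors is a nonzero multiple of $(\Tr W)^{d_+}(\Tr W^*)^{d_-}$, where $d_\pm=\sum(\nu_i)_\pm$. The other monomials have fewer factors. Since $\tr W\to r$ in probability, the second claim follows.

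(c) Let $\mu$ be a weight of the representation $\nu$, drawn according to multiplicity. Its coordinates are exchangeable and sum to $\langle\nu\rangle$. The expectation on the right is $\sum_\nu\pi_\nu\|\xi_\nu\|_2^2$, with $\pi_\nu=\mathbb P(\mu_1\ne0)$. Multiplicities are symmetric and unimodal along $\mathfrak{sl}_2$-strings. So for $n\ne0$,
\[
(|n|-1)\,\mathbb P(\mu_1=0,\mu_2=n)\le\mathbb P(\mu_1\ne0,\ \mu_2\ne0,\ \mu_1+\mu_2=n).
\]
Summing over $n$ gives $\E[|\mu_2|\one_{\mu_1=0}]\le\pi_\nu$. By exchangeability, the left side is at least $(1-\pi_\nu)|\langle\nu\rangle|/(N-1)$. Hence $\pi_\nu\ge\frac13$ when $|\langle\nu\rangle|>N/2$.
\end{proof}

\subsection{Polynomial inequalities}
\begin{lem}\label{l:polyn}
\textup{(a)} Let $P$ be a polynomial of degree at most $d$ in $(\gamma,\bar\gamma)$, nonnegative on $\mathrm U(2)$. Then $\sup_{\mathrm U(2)}P\le C\int P$, and $\{P<\delta\int P\}$ has Haar measure at most $C\delta^c$. The constants depend only on $d$.

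\textup{(b)} If $P$ is a sum of squared moduli of holomorphic polynomials of degree at most $2$ on $M_2(\C)$, then $P(\gamma)\le C\int_{\mathrm U(2)}P$ whenever $\|\gamma\|\le2$.

\textup{(c)} If $B\ge0$ and $y$ is a uniform unit vector in $\C^n$, then $\mathbb P(y^*By<\delta n^{-1}\Tr B)\le C\delta^c$, with absolute constants.
\end{lem}

\begin{proof}
The first part of (a) and part (b) are equivalences of norms in finite dimension. For (b), recall that a holomorphic polynomial is determined by its restriction to $\mathrm U(2)$. The second part of (a) is the Remez inequality for trigonometric polynomials, applied in Euler angles. For (c), write $y=g/|g|$ with $g$ Gaussian. Apply the Carbery--Wright inequality \cite{CW} to $g^*Bg$ and Markov's inequality to $|g|^2$.
\end{proof}

\subsection{Traces of words}
Call $\Tr(U^{\epsilon_1}B_1\cdots U^{\epsilon_d}B_d)$, with $\epsilon_i=\pm1$, \emph{reduced} if $\tau(B_i)=0$ whenever $\epsilon_{i+1}=-\epsilon_i$. Indices are cyclic.

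\begin{propo}[\cite{MSS}]\label{p:mss}
Consider independent Haar unitary matrices, and bounded deterministic matrices that converge in $*$-distribution. The centered traces of $*$-polynomials in these matrices converge jointly, with all moments, to Gaussian variables. A reduced trace has mean $o(N)$. For reduced traces $Z,Z'$ with data $(\epsilon_i,B_i)_{i\le d}$ and $(\epsilon'_i,B'_i)_{i\le d'}$,
\[
\E(Z-\E Z)\overline{(Z'-\E Z')}\to\one_{d=d'}\sum_{k=0}^{d-1}\prod_{i=1}^d\one_{\epsilon_i=\epsilon'_{i+k}}\,\tau\big(B_i(B'_{i+k})^*\big).
\]
\end{propo}

The last formula is the covariance rule of second order freeness, after writing each $B_i$ as $(B_i-\tau(B_i))+\tau(B_i)$.

\begin{thebibliography}{99}
\bibitem{BES} Z. Bao, L. Erd\H os, K. Schnelli, \emph{Local single ring theorem on optimal scale}, Ann. Probab. 47 (2019).
\bibitem{BD} A. Basak, A. Dembo, \emph{Limiting spectral distribution of sums of unitary and orthogonal matrices}, Electron. Commun. Probab. 18 (2013).
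\bibitem{BGR} F. Benaych-Georges, J. Rochet, \emph{Fluctuations for analytic test functions in the Single Ring Theorem}, arXiv:1504.05106.
\bibitem{BZ} H. Bercovici, P. Zhong, \emph{The Brown measure of a sum of two free random variables, one of which is $R$-diagonal}, preprint (2022).
\bibitem{CW} A. Carbery, J. Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$}, Math. Res. Lett. 8 (2001).
\bibitem{CES} G. Cipolloni, L. Erd\H os, D. Schr\"oder, \emph{Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, P. Zhong, \emph{Brown measures and spectral convergence for arbitrary GUE polynomials}, arXiv:2611.12785.
\bibitem{CM} B. Collins, C. Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
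\bibitem{DS} J.-P. Dedieu, M. Shub, \emph{On random and mean exponents for unitarily invariant probability measures on $GL_n(\C)$}, Ast\'erisque 287 (2003).
\bibitem{Fy} Y. V. Fyodorov, \emph{On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry}, Comm. Math. Phys. 363 (2018).
\bibitem{FK} Y. V. Fyodorov, B. A. Khoruzhenko, \emph{On absolute moments of characteristic polynomials of a certain class of complex random matrices}, Comm. Math. Phys. 273 (2007).
\bibitem{GKZ} A. Guionnet, M. Krishnapur, O. Zeitouni, \emph{The single ring theorem}, Ann. of Math. 174 (2011).
\bibitem{HL} U. Haagerup, F. Larsen, \emph{Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras}, J. Funct. Anal. 176 (2000).
\bibitem{HS} U. Haagerup, H. Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. 100 (2007).
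\bibitem{Han} Y. Han, \emph{Brown measure convergence for the spectrum of polynomials in Ginibre matrices}, arXiv:2606.01664.
\bibitem{HZ} C.-W. Ho, P. Zhong, \emph{Deformed single ring theorems}, arXiv:2210.11147.
\bibitem{Hua} L. K. Hua, \emph{Harmonic analysis of functions of several complex variables in the classical domains}, Amer. Math. Soc., 1963.
\bibitem{Ko} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. 74 (1989).
\bibitem{Kr} M. Krishnapur, \emph{From random matrices to random analytic functions}, Ann. Probab. 37 (2009).
\bibitem{MSS} J. A. Mingo, P. \'Sniady, R. Speicher, \emph{Second order freeness and fluctuations of random matrices II. Unitary random matrices}, Adv. Math. 209 (2007).
\bibitem{RS} B. Rider, J. W. Silverstein, \emph{Gaussian fluctuations for non-Hermitian random matrix ensembles}, Ann. Probab. 34 (2006).
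\bibitem{RV} B. Rider, B. Vir\'ag, \emph{The noise in the circular law and the Gaussian free field}, Int. Math. Res. Not. (2007).
\bibitem{WF} Y. Wei, Y. V. Fyodorov, \emph{On the mean density of complex eigenvalues for an ensemble of random matrices with prescribed singular values}, arXiv:0809.2726.
\end{thebibliography}

\end{document}
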